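\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rk}}
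\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{General density for real semisimple groups\\
and the Sarnak--Xue conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification: 22E46, 11F72.
Keywords: density hypothesis, weak injective radius, principal congruence
subgroups.}
\endgroup

\begin{abstract}
For towers of cocompact lattices in a real semisimple group, we show that the
weak injective radius property implies the density hypothesis on the whole
unitary dual, with the same parameter and with the exponent of Weyl's law in
the spectral aspect. This settles a conjecture of Golubev and Kamber, whose
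spherical case is due to Lutsko. We then prove that the principal congruence
subgroups of every irreducible cocompact arithmetic lattice have this property
with the optimal parameter. The multiplicity conjecture of Sarnak and Xue
follows for these lattices, in every rank and every Lie type.
\end{abstract}

\section{Introduction}

Throughout, $G$ is a noncompact connected semisimple real Lie group with
finite center, $K$ is a maximal compact subgroup, and $\rk G$ is the rank of
the complexified Lie algebra. A \emph{tower} is any family of finite index
subgroups $\Gamma_N$ of a cocompact lattice $\Gamma_1$. We write
$V_N=[\Gamma_1:\Gamma_N]$. For $\pi$ in the unitary dual $\widehat G$, let
$m(\pi,\Gamma)$ be its multiplicity in $L^2(\Gamma\backslash G)$, and let
$p(\pi)\in[2,\infty]$ be the infimum of the $p\geq2$ such that its $K$-finite
matrix coefficients lie in $L^p(G)$. We measure the height of $\pi$ by
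$\Lambda(\pi)=1+\norm{\chi_\pi}^2$, where $\chi_\pi$ is the infinitesimal
character and the norm is Hermitian. Put
\[
 M(L,\Gamma,p)=\sum_{\Lambda(\pi)\leq L,\ p(\pi)\geq p}m(\pi,\Gamma),
\]
and let $M_{\mathrm{sph}}(L,\Gamma,p)$ be the same sum over spherical $\pi$.
For spherical $\pi$ the height is comparable to one plus the Laplace
eigenvalue.

Golubev and Kamber conjectured that a lattice point bound, the weak injective
radius property (Definition~\ref{def:wirp}), implies density bounds for both
the spherical and the general spectrum \cite[Conjecture~1.7]{GK}. Lutsko
\cite{Lutsko} proved the spherical half, with an unspecified power of $L$. Our
first theorem treats all representations and determines the power.

\begin{theorem}\label{thm:main}
Suppose that a tower $(\Gamma_N)$ has the weak injective radius property with
parameter $0<\alpha\leq1$. Then, for all $L\geq0$, $p\geq2$ and $\epsilon>0$,
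\begin{align}
 M(L,\Gamma_N,p)&\ll_\epsilon(1+L)^{(\dim G+\rk G)/4}\,
     V_N^{1-\alpha(1-2/p)+\epsilon},\label{eq:main}\\
 M_{\mathrm{sph}}(L,\Gamma_N,p)&\ll_\epsilon(1+L)^{\dim(G/K)/2}\,
     V_N^{1-\alpha(1-2/p)+\epsilon}.\label{eq:main-sph}
\end{align}
\end{theorem}

Both powers of $L$ are attained at $p=2$; see Remark~\ref{rem:sharp}.

\begin{corollary}\label{cor:equivalence}
For a tower and $0<\alpha\leq1$, the following are equivalent.
\begin{enumerate}
\item The weak injective radius property holds with parameter $\alpha$.
\item The bounds \eqref{eq:main} and \eqref{eq:main-sph} hold.
\item The general density hypothesis of \cite{GK} holds: for each precompact
$A\subset\widehat G$,
\[
 \sum_{\pi\in A,\ p(\pi)\geq p}m(\pi,\Gamma_N)
 \ll_{A,\epsilon}V_N^{1-\alpha(1-2/p)+\epsilon}.
\]
\item For each fixed $L$, one has
$M_{\mathrm{sph}}(L,\Gamma_N,p)\ll_{L,\epsilon}V_N^{1-\alpha(1-2/p)+\epsilon}$.
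\end{enumerate}
\end{corollary}

Our second theorem removes the hypothesis for principal congruence subgroups.
Let $\bG$ be a simply connected, absolutely almost simple, anisotropic group
over a number field $F$, with a fixed faithful matrix representation. Let $G$
be the product of the noncompact groups $\bG(F_v)$, $v\mid\infty$, and assume
there is at least one. For a nonzero ideal $\fq\subset\cO_F$, let
$\Gamma(\fq)$ consist of the integral $\gamma\in\bG(F)$ with
$\gamma\equiv1\pmod\fq$, and put $V(\fq)=[\Gamma(1):\Gamma(\fq)]$. Up to
isogeny, compact factors and commensurability, every irreducible cocompact
arithmetic lattice is such a $\Gamma(1)$. The length $\ell$ below is defined
in Section~\ref{sec:prelim}. The ball $\ell\leq d$ has volume $\ee^d$ up to a
power of $d$.

\begin{theorem}\label{thm:congruence}
The tower $(\Gamma(\fq))$ has the weak injective radius property with
parameter $\alpha=1$. For all $\fq$, $L\geq0$, $p\geq2$, $d\geq0$ and
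$\epsilon>0$,
\begin{align}
 M(L,\Gamma(\fq),p)&\ll_\epsilon(1+L)^{(\dim G+\rk G)/4}\,
      V(\fq)^{2/p+\epsilon},\label{eq:SX}\\
 \#\{\gamma\in\Gamma(\fq):\ell(\gamma)\leq d\}
 &\ll_\epsilon(1+d)^CV(\fq)^\epsilon
      \Bigl(\frac{\ee^d}{V(\fq)}+\ee^{d/2}\Bigr),\label{eq:SX-count}
\end{align}
where $C=C(G)$. In particular
$m(\pi,\Gamma(\fq))\ll_{\pi,\epsilon}V(\fq)^{2/p(\pi)+\epsilon}$ for every
$\pi\in\widehat G$.
\end{theorem}

The last assertion is the multiplicity conjecture of Sarnak and Xue \cite{SX}.
In real rank one, \eqref{eq:SX-count} is their counting conjecture. Together
with the spectral gap \cite{Clozel} and \cite[Theorem~1.5]{GK}, the theorem
also gives the optimal lifting property for these towers. The constants are
ineffective, because we use the Brauer--Siegel theorem. We do not treat
noncocompact lattices, and we do not prove the extension to arbitrary
congruence subgroups proposed in \cite[Conjectures~1.1 and~2.4]{GK}.

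\subsection*{Relation to previous work}

Sarnak and Xue proved their conjectures for $\mathrm{SL}_2(\R)$ and
$\mathrm{SL}_2(\C)$, and reached $\alpha=5/6$ for $\mathrm{SU}(2,1)$. Products
of groups $\mathrm{SL}_2$ are treated in \cite{FHMM}, uniformly in the
lattice, by estimating orbital integrals in the trace formula. Golubev and
Kamber proved their conjecture for $p$-adic groups. For real groups they
proved the bound for one fixed $\pi$, and showed that spherical density with
polynomial dependence on $L$ implies weak injective radius
\cite[Theorems~1.6, 1.8 and~1.10]{GK}. The passage from point counts to
multiplicities through the pre-trace formula is common to
\cite{SX,GK,Lutsko} and to this paper.

In higher rank, the Kuznetsov formula gives density theorems for
$\mathrm{SL}_n$ and certain inner forms \cite{Blomer,AB,ABN}. The endoscopic
classification gives the conjecture, and often stronger bounds, for
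cohomological representations of many unitary groups and of $\mathrm{SO}_5$
\cite{MS,DG,EGG}. We use neither tool.

Our lower bound for characters combines the work of Hecht and Schmid \cite{HS}
with the interpolation argument behind Tur\'an's second main theorem
\cite{Turan}. Arranging the trace formula as a sum over characteristic
polynomials follows \cite{FLN}, and the evaluation of one term by local
densities is as in \cite{BR}. The bounds for $p$-adic orbital integrals in
\cite{ST} lose a power of the prime, which we cannot afford. For regular
classes in $\mathrm{GL}_n$ there is a sharp bound in \cite{Yun}. We obtain one
in general by projecting to coordinate spaces, as in Oesterl\'e's volume
estimate \cite{Oe}.

\subsection*{Proof mechanism}

Put $\vartheta(\pi)=1-2/p(\pi)$. In place of spherical functions we use the
character of $\pi$, multiplied by the square root of the Weyl discriminant. On
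a Cartan subgroup this is an exponential sum with boundedly many terms. Its
top terms are characters of genuine, not virtual, representations of a Levi
subgroup, so they cannot cancel. It therefore has mean square at least
$R^{-C}\ee^{R\vartheta(\pi)}$ on a set of elements of length at most $R+O(1)$,
uniformly in $\pi$. A large sieve inequality bounds the sum of these squares
over the spectrum by a lattice point count of radius $2R$. Taking
$R=\alpha\log V_N+O(1)$ gives Theorem~\ref{thm:main}.

For Theorem~\ref{thm:congruence}, let $q$ be the norm of $\fq$. We estimate
the count at $R=\log V(\fq)$ one geometric conjugacy class at a time. A class
of dimension $2u$ contributes at most $V(\fq)q^{-u+\epsilon}$. On the other
hand, only $O(q^u)$ classes of dimension $2u$ occur. The reason is that the
coefficients of the characteristic polynomial of $\gamma\equiv1\pmod\fq$
satisfy congruences modulo $\fq^{d_1},\dots,\fq^{d_r}$, where the $d_j$ are
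the degrees of the Weyl group. At this radius the coefficients range over
intervals longer than the moduli, so each congruence can be used in full.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}

Write $G=K\exp(\overline{\mathfrak a^+})K$, let $\mu(g)$ be the Cartan
projection, and let $\rho$ be half the sum of the positive restricted roots
with multiplicities. The length $\ell(g)=2\rho(\mu(g))$ is subadditive and
invariant under inversion. The balls $B_R=\{\ell\leq R\}$ satisfy
$B_{s+t}=B_sB_t$. With $\Xi$ denoting Harish-Chandra's spherical function,
\begin{equation}\label{eq:basic}
 \vol B_R\ll(1+R)^C\ee^R,\qquad
 \Xi(g)\ll(1+\ell(g))^C\ee^{-\ell(g)/2}.
\end{equation}
The spherical function of a spherical $\pi\in\widehat G$ is
$O((1+\ell)^C\ee^{-\ell/p(\pi)})$, uniformly in $\pi$; see
\cite[Section~4.6]{GV}. We put $M_0=Z_K(\mathfrak a)$, and $W$ always denotes
the Weyl group of the complexified Lie algebra. Real parts of infinitesimal
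characters are taken with respect to the real span of the roots. The constant
$C$ may change from line to line.

\subsection{The weak injective radius property}

For a cocompact lattice $\Gamma$ and a compactly supported $\phi\geq0$, put
\[
 \cT_\Gamma(\phi)=\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}
 \phi(x^{-1}\gamma x)\dd x.
\]

\begin{definition}\label{def:wirp}
A tower has the \emph{weak injective radius property with parameter $\alpha$}
if, for some $C_0\geq0$ and all $\epsilon>0$,
\[
 \cT_{\Gamma_N}(\one_{B_d})\ll_\epsilon V_N^{1+\epsilon}\ee^{d/2}
 \qquad(0\leq d\leq2\alpha\log V_N-C_0).
\]
\end{definition}

This is the formulation of \cite{Lutsko}. It is equivalent to that of
\cite{GK}, since $\Gamma_1$ is cocompact. The proof of Lemma~\ref{lem:wirp}
shows that one may take $C_0=0$.

\subsection{The geometric trace bound}

For bounded $f$ of compact support, the operator $R_\Gamma(f)$ on
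$L^2(\Gamma\backslash G)$ has kernel $\sum_\gamma f(x^{-1}\gamma y)$. Let
$\cS_\Gamma(R)$ be the least constant such that
\begin{equation}\label{eq:sieve}
 \sum_\pi m(\pi,\Gamma)\norm{\pi(f)}_\HS^2=\norm{R_\Gamma(f)}_\HS^2
 \leq\cS_\Gamma(R)\norm f_2^2
\end{equation}
for all such $f$ supported in $B_R$. It does not decrease when $R$ grows or
when $\Gamma$ is replaced by a subgroup of finite index.

\begin{lemma}\label{lem:sieve}
The following hold, with constants independent of $\Gamma$.
\begin{enumerate}
\item If $f$ is supported in a compact $K$-bi-invariant set $\cE$, then
$\norm{R_\Gamma(f)}_\HS^2\leq\norm f_2^2\,\cT_\Gamma(\Xi\one_{\cE\cE^{-1}})$.
\item If $R\geq R_0\geq1$, then
$\cS_\Gamma(R)\ll\vol(B_{R-R_0+2})\,\cS_\Gamma(R_0)$.
\item If $d\geq0$, then
$\cT_\Gamma(\one_{B_d})\ll(1+d)^C\ee^{d/2}\cS_\Gamma(d/2+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define $f^\#\geq0$ by
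$f^\#(g)^2=\int_K\int_K\abs{f(kgk')}^2\dd k\dd k'$. In the integral of the
squared kernel, replace $(x,y)$ by $(xk^{-1},yk')$ and average over $k,k'$.
Minkowski's inequality gives
\[
 \norm{R_\Gamma(f)}_\HS^2\leq\norm{R_\Gamma(f^\#)}_\HS^2
 =\cT_\Gamma\bigl(f^\#*(f^\#)^*\bigr),
\]
where $f^*(g)=\overline{f(g^{-1})}$. The convolution is supported in
$\cE\cE^{-1}$. It is a matrix coefficient of a $K$-fixed vector in $L^2(G)$,
so it is at most $\norm f_2^2\,\Xi$ by \cite{CHH}.

(2) A packing argument covers $B_{R-R_0+1}$ by $O(\vol B_{R-R_0+2})$ right
translates of $B_1$. Hence as many right translates of $B_{R_0}$ cover $B_R$.
Split $f$ into pieces with disjoint supports, one in each translate.
Translation preserves the Hilbert--Schmidt norm, so Cauchy--Schwarz gives the
claim.

(3) For $f=\one_{B_{d/2+1}}$ we have $f*f^*\geq\vol(B_1)\one_{B_d}$. Apply
\eqref{eq:sieve} and \eqref{eq:basic}.
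\end{proof}

Since $\cT_{\Gamma_N}(\phi)\leq V_N\cT_{\Gamma_1}(\phi)$, part (1) gives
\begin{equation}\label{eq:trivial}
 \cS_{\Gamma_N}(R)\ll_RV_N.
\end{equation}

\begin{lemma}\label{lem:wirp}
The weak injective radius property with parameter $\alpha$ is equivalent to
$\cS_{\Gamma_N}(1+\alpha\log V_N)\ll_\epsilon V_N^{1+\epsilon}$.
\end{lemma}

\begin{proof}
Assume the property, and put $R_0=\alpha\log V_N-C_0-1$. By
\eqref{eq:trivial} we may suppose $R_0\geq1$. Summing over shells of unit
width and using \eqref{eq:basic}, we get
$\cT_{\Gamma_N}(\Xi\one_{B_{2R_0}})\ll V_N^{1+\epsilon}$. Now use parts (1)
and (2) of Lemma~\ref{lem:sieve}. The converse is part (3).
\end{proof}

\section{A uniform lower bound for characters}

\subsection{Characters and homology}

To argue by induction, we consider reductive groups $J$ in Harish-Chandra's
class with compact center. A \emph{module} is a Harish-Chandra module $\Pi$ of
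finite length. Let $\Theta_\Pi$ be its character. On the regular set put
\[
 \Phi_\Pi=\abs D^{1/2}\Theta_\Pi,\qquad
 D(h)=\prod_\beta(1-\ee^\beta(h)),
\]
where $\beta$ runs over the roots of the Cartan subalgebra centralizing $h$.
We call $h$ \emph{$c$-regular} if every factor has modulus at least $c$.

Let $H_i$ span the extreme rays of the positive chamber of $J$, with
$2\rho(H_i)=1$. Let $J_i\exp(\R H_i)N_i$ be the Langlands decomposition of the
corresponding maximal parabolic subgroup. The group $J_i$ belongs to our class
and has smaller real rank. Denote by $\Pi^j_\lambda$ the generalized
eigenspace of $H_i$, with eigenvalue $\lambda-\frac12$, in the homology
$H_j(\bar{\mathfrak n}_i,\Pi)$ of the opposite nilradical. It is a
$J_i$-module. For $\Pi\neq0$ these spaces do not all vanish, and we let
$\lambda_i(\Pi)$ be the largest real part of a $\lambda$ which occurs. We use
four known facts.

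\begin{enumerate}
\item[(H1)] If $\mathcal C$ is a compact set of regular elements of $J_i$,
there is $t_0(\mathcal C)\geq1$ such that
\[
 \Phi_\Pi(y\exp tH_i)=\sum_\lambda\ee^{t\lambda}\sum_j(-1)^j
 \Phi_{\Pi^j_\lambda}(y)\qquad(y\in\mathcal C,\ t\geq t_0)
\]
for all $\Pi$. This is Osborne's character formula \cite[Theorem~3.6]{HS}. We
take $t_0$ so large that the roots in $\mathfrak n_i$ have modulus at least
$2$ on these elements.
\item[(H2)] There is $\delta=\delta(J)>0$ such that $\Pi^j_\lambda=0$ whenever
$j>0$ and $\re\lambda>\lambda_i(\Pi)-\delta$. Indeed, an exponent in higher
homology is obtained from one in degree zero by subtracting a nonzero sum of
roots of $\mathfrak n_i$ \cite[Proposition~2.32]{HS}.
\item[(H3)] If the composition factors of $\Pi$ have at most $n$ infinitesimal
characters, then at most $n\abs W$ values of $\lambda$, and at most $n\abs W$
infinitesimal characters of $J_i$, occur in the homology \cite{CO}.
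\item[(H4)] If $\Pi$ is irreducible, $2\leq p<\infty$, and
$2\lambda_i(\Pi)<1-2/p$ for all $i$, then the $K$-finite matrix coefficients
of $\Pi$ lie in $L^p(J)$ \cite{CM}, \cite[Section~6]{HS}.
\end{enumerate}

\subsection{Descent to a Levi subgroup}

\begin{lemma}\label{lem:descent}
Let $\Pi\neq0$ have at most $n$ infinitesimal characters, and suppose
$\lambda_i=\lambda_i(\Pi)\geq0$. Put $n'=n\abs W$, and let
$m\geq t_0(\mathcal C)$ be an integer. There is a nonzero $J_i$-module $\Pi'$,
with at most $n'$ infinitesimal characters, such that
\[
 \abs{\Phi_{\Pi'}(y)}\ll_{J,n}m^{n'}\ee^{-m\lambda_i}
 \sum_{k=0}^{n'-1}\abs{\Phi_\Pi(y\exp(m+k)H_i)}\qquad(y\in\mathcal C).
\]
\end{lemma}

\begin{proof}
For each $\lambda$ which occurs, put $z_\lambda=\ee^{\lambda-\lambda_i}$.
These are at most $n'$ numbers, and their largest modulus is $1$. Let
$\eta=\min(\frac12,1-\ee^{-\delta})/m$. Choose $\varrho\in(1-\eta,1)$ at
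distance at least $\eta/2n'$ from every $\abs{z_\lambda}$. With
$w(z)=\prod_\lambda(z-z_\lambda)$, define
\[
 P(z)=\frac1{2\pi i}\oint\zeta^{-m}
      \frac{w(\zeta)-w(z)}{w(\zeta)(\zeta-z)}\dd\zeta,
\]
the integral being over the boundary of the annulus $\varrho<\abs\zeta<2$.
This is a polynomial $\sum_{k<n'}p_kz^k$ with
$p_k\ll\varrho^{-m}\eta^{-n'}\ll m^{n'}$. By Cauchy's formula,
$z_\lambda^mP(z_\lambda)$ equals $1$ if $\abs{z_\lambda}>\varrho$ and $0$
otherwise. Since $\varrho>\ee^{-\delta}$, facts (H1) and (H2) give
\[
 \sum_kp_k\ee^{-(m+k)\lambda_i}\Phi_\Pi(y\exp(m+k)H_i)=\Phi_{\Pi'}(y),
 \qquad\Pi'=\bigoplus_{\abs{z_\lambda}>\varrho}\Pi^0_\lambda\neq0.\qedhere
\]
\end{proof}

\subsection{The mass estimate}

\begin{lemma}\label{lem:nonvanishing}
For each $J$ and $n$ there is a finite measure $\kappa$, supported on a
compact set of regular elements in finitely many Cartan subgroups, such that
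$\int\abs{\Phi_\Pi}^2\dd\kappa\geq1$ for every nonzero module $\Pi$ with at
most $n$ infinitesimal characters.
\end{lemma}

\begin{proof}
We induct on the real rank. The character depends only on the composition
factors, so we may take $\Pi$ semisimple. We construct one measure for each of
the cases below, add them, and rescale.

Suppose $\lambda_i(\Pi)\geq0$ for some $i$. Let $\kappa_i$ be the measure for
$J_i$ and $n'$. Apply Lemma~\ref{lem:descent} on its support, with one fixed
$m$. The sum over $k<n'$ of the translates of $\kappa_i$ by $\exp(m+k)H_i$
then gives $\abs{\Phi_\Pi}^2$ an integral $\gg1$.

Otherwise, by (H4), $\Pi$ is a sum of discrete series representations. This
includes the case of compact $J$. Then $J$ has a compact Cartan subgroup $T$,
and Harish-Chandra's orthogonality relations \cite{HC66,HC75} give
$\int_T\abs{\Phi_\Pi}^2\gg1$. On each component of $T$, the function
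$\abs{\Phi_\Pi}$ is the modulus of a trigonometric polynomial with at most
$n'$ terms. Hence $\sup_T\abs{\Phi_\Pi}^2\ll_n\int_T\abs{\Phi_\Pi}^2$. We may
therefore delete a fixed neighborhood of the singular set, of small measure,
and retain half the integral.
\end{proof}

\begin{proposition}\label{prop:mass}
There are $c>0$ and finitely many Cartan subgroups of $G$ with the following
property. For each $R\geq1$ there is a measure $\kappa_R$ of mass $O(R^C)$,
supported on $c$-regular elements of these subgroups of length at most $R+C$,
such that
\[
 \int\abs{\Phi_\pi}^2\dd\kappa_R\geq\ee^{R\vartheta(\pi)}
 \qquad\text{for every }\pi\in\widehat G.
\]
\end{proposition}

\begin{proof}
If $\vartheta(\pi)=0$, the measure of Lemma~\ref{lem:nonvanishing} for $G$
suffices. If $\vartheta(\pi)>0$, then (H4) gives an index $i$ with
$2\lambda_i(\pi)\geq\vartheta(\pi)$. Let $\kappa_i$ be the measure for $J_i$
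and $\abs W$, and put $m=\lceil R+t_0\rceil$. By Lemma~\ref{lem:descent},
\[
 \sum_{k<\abs W}\int\abs{\Phi_\pi(y\exp(m+k)H_i)}^2\dd\kappa_i(y)
 \gg R^{-C}\ee^{R\vartheta(\pi)}.
\]
Take for $\kappa_R$ a suitable multiple of the sum of all these measures.
\end{proof}

\section{Test functions}

For $1\leq Q_0\leq Q$, let $\widehat G(Q_0,Q)$ be the set of $\pi$ with
$\norm{\re\chi_\pi}\leq Q_0$ and $\norm{\chi_\pi}\leq Q$. Let $\Omega_K\geq0$
be the Casimir operator of $K$, and put
$\mathcal D=(1+Q^{-2}\Omega_K)^{\dim G}$.

\begin{lemma}\label{lem:K-types}
For $\pi\in\widehat G(Q_0,Q)$,
\[
 \norm{\pi(\mathcal D)^{-1}}_\HS^2
 \ll Q_0^{(\dim M_0-\rk M_0)/2}Q^{\dim(K/M_0)}.
\]
\end{lemma}

\begin{proof}
By the subrepresentation theorem \cite{CM}, $\pi|_K$ embeds in
$\operatorname{Ind}_{M_0}^K\xi$, where $\xi$ is irreducible and its
infinitesimal character is a restriction of a Weyl conjugate of
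$\re\chi_\pi$. Weyl's dimension formula gives
$\dim\xi\ll Q_0^{(\dim M_0-\rk M_0)/2}$. Let $k_t>0$ be the heat kernel of
$K$. The trace of $\ee^{-t\Omega_K}$ on the induced representation is at most
\[
 \dim\xi\int_{M_0}k_t(x)\dd x\ll\dim\xi\,(1+t^{-1})^{\dim(K/M_0)/2},
\]
because the integral is the heat trace of $K/M_0$. Replace $t$ by $t/Q^2$ and
integrate against $\ee^{-t}t^{2\dim G-1}\dd t$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Fix a Cartan subalgebra $\fh$ and $c>0$, and put $a=(\dim M_0+\rk M_0)/2$. If
$h\in Z_G(\fh)$ is $c$-regular, $R\geq1$ and $\ell(h)\leq R$, then
\[
 \sum_{\pi\in\widehat G(Q_0,Q)}m(\pi,\Gamma)\abs{\Phi_\pi(h)}^2
 \ll Q_0^aQ^{\dim(G/K)}\cS_\Gamma(R).
\]
\end{lemma}

\begin{proof}
We first construct functions with prescribed orbital integrals. Consider
\[
 \Psi(X,Y)=\ee^Xh\ee^Y\ee^{-X}\qquad(X\in U\subset\fh^\perp,\ Y\in U'\subset\fh),
\]
where $U,U'$ are small balls independent of $h$. The element $h\ee^Y$ is
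$c/2$-regular. If $\Psi(X,Y)=\Psi(X',Y')$, then $\ee^{-X'}\ee^X$ normalizes
$\fh$ and is close to $1$. It lies in $\exp\fh$ near $1$, which forces $X=X'$
and then $Y=Y'$. So $\Psi$ is injective. Its differential is
\[
 \Psi^{-1}\mathrm d\Psi=\Ad(\ee^X)
 \bigl[(\Ad(h\ee^Y)^{-1}-1)(\ee^{-X}\mathrm d\ee^X)+\mathrm dY\bigr].
\]
Thus the Jacobian is $\abs{D(h\ee^Y)}j(X)$, with $j>0$ independent of $h$. On
$\fh^\perp$, the operator $(\Ad(h\ee^Y)^{-1}-1)^{-1}$ and all its
$Y$-derivatives are bounded uniformly in $h$. Hence left-invariant vector
fields pull back to vector fields with uniformly bounded coefficients and
derivatives. The derivatives of $\log\abs{D(h\ee^Y)}$ are also uniformly
bounded.

Fix $b\in C_c^\infty(U)$ with $\int bj=1$. For $\phi\in C_c^\infty(U')$,
define $f_\phi$, supported in the image of $\Psi$, by
\[
 f_\phi(\Psi(X,Y))=\abs{D(h\ee^Y)}^{-1/2}b(X)\phi(Y).
\]
Its support lies in $B_{R+C}$, and the preceding remarks give
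\begin{equation}\label{eq:test}
 \Tr\pi(f_\phi)=\int\Phi_\pi(h\ee^Y)\phi(Y)\dd Y,\qquad
 \norm{\mathcal Df_\phi}_2\ll
 \sum_{\abs\beta\leq2\dim G}Q^{-\abs\beta}\norm{\partial^\beta\phi}_2.
\end{equation}
Here $\mathcal D$ acts as a left-invariant differential operator.

Next we recover $\Phi_\pi(h)$ from finitely many such traces. Write
$\fh=\mathfrak t\oplus\mathfrak a'$ for the compact and split parts. By
Harish-Chandra's regularity theory \cite[Chapter~X]{Knapp},
\[
 \Phi_\pi(h\ee^Y)=\sum_{w\in W}P_w(Y)\ee^{w\chi_\pi(Y)}\qquad(Y\in U'),
\]
with polynomials $P_w$ of degree less than $\abs W$. The Weyl numerator of the
character is analytic away from the walls of the real roots. It is therefore
analytic and periodic along $\mathfrak t$, so only exponents which are
imaginary on $\mathfrak t$ occur. Choose coordinates $Y_l$ adapted to the
decomposition of $\fh$. Put $Q_l=Q_0$ for coordinates on $\mathfrak t$ and
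$Q_l=Q$ for those on $\mathfrak a'$. In the variables $Q_lY_l$, every exponent
which occurs has components of modulus at most some $C_1$.

Fix $\phi_0\in C_c^\infty(\R)$ of mass one, with support so small that
$\hat\phi_0(\zeta)=\int\phi_0(y)\ee^{\zeta y}\dd y$ has modulus at least
$\frac12$ for $\abs\zeta\leq2C_1$. For each $l$, interpolate $1/\hat\phi_0$ at
the $l$th components of the exponents, each with multiplicity $\abs W$. By
Hermite's formula the interpolating polynomial $p_l$ has bounded coefficients
and degree less than $\abs W^2$. Integration against $p_l(-\partial)\phi_0$
evaluates at zero every exponential polynomial in question. Consequently
\[
 \abs{\Phi_\pi(h)}^2\ll\sum_\phi\abs{\Tr\pi(f_\phi)}^2,
\]
where $\phi$ runs over the functions $\prod_lQ_l\phi_0^{(k_l)}(Q_lY_l)$ with
$0\leq k_l<\abs W^2$. These do not depend on $\pi$. By \eqref{eq:test},
\[
 \norm{\mathcal Df_\phi}_2^2\ll\prod_lQ_l\leq Q_0^{\rk M_0}Q^{\dim\mathfrak a}.
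\]

Finally,
$\abs{\Tr\pi(f_\phi)}\leq\norm{\pi(\mathcal Df_\phi)}_\HS
\norm{\pi(\mathcal D)^{-1}}_\HS$. Square this and sum over $\pi$, using
Lemma~\ref{lem:K-types}, \eqref{eq:sieve} and Lemma~\ref{lem:sieve}(2). The
result follows because $\dim\mathfrak a+\dim(K/M_0)=\dim(G/K)$.
\end{proof}

Integrating Lemma~\ref{lem:pointwise} against the measure of
Proposition~\ref{prop:mass} proves the following.

\begin{proposition}\label{prop:master}
For every cocompact lattice $\Gamma<G$, all $R\geq1$ and $1\leq Q_0\leq Q$,
\[
 \sum_{\pi\in\widehat G(Q_0,Q)}m(\pi,\Gamma)\,\ee^{R\vartheta(\pi)}
 \ll_GR^CQ_0^aQ^{\dim(G/K)}\cS_\Gamma(R).
\]
\end{proposition}

\section{The contribution of a conjugacy class}\label{sec:class}

In this section and the next, $\bG$ is as in Theorem~\ref{thm:congruence}, and
$q\geq2$ is the norm of $\fq$. Let $K(\fq)$ be the principal congruence
subgroup of the finite adelic points. Strong approximation and the formula for
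the order of a finite reductive group give
\[
 V(\fq)=[K(1):K(\fq)]\asymp q^{\dim\bG}.
\]

Fix an isomorphism of $\bG$ with a Chevalley group $\mathcal G$ over a finite
extension $F'$ of $F$. Choose an integer $N_0$ such that, for every $\fq$, the
group $K(N_0\fq)$ maps to integral points of $\mathcal G$ congruent to $1$
modulo $\fq$. We also require $N_0$ to be divisible by $3$, by the primes
ramified in $F'$, and by the primes where $\bG$ or its Killing form has bad
reduction. Put
\[
 \Gamma=\Gamma(N_0\fq),\qquad\mathcal K=K(N_0\fq)=\prod_v\mathcal K_v.
\]

Since $\bG$ is anisotropic, every $\gamma\in\Gamma$ is semisimple. Its
eigenvalues are units congruent to $1$ modulo $3$, so they generate a
torsion-free group. The Zariski closure of $\langle\gamma\rangle$ is therefore
a torus. Hence, over $\overline F$, the centralizer $I$ is a Levi subgroup and
$\gamma$ lies in its connected center. The group $I$ has no nontrivial
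$F$-rational characters. Let $Y=\bG/I$ be the geometric conjugacy class of
$\gamma$. If $\nu(\cdot)$ denotes the number of positive roots, then
\[
 \dim Y=2u,\qquad u=\nu(\bG)-\nu(I).
\]

\subsection{Local measures}

Let $D(\gamma)\in\cO_F$ now be the determinant of $1-\Ad\gamma$ on
$\mathfrak g/\mathfrak i$. Multiply it by the determinant of the Killing form
on $\mathfrak g/\mathfrak i\cong\mathfrak i^\perp$. This defines an invariant
$F$-rational section $\omega^2$ of the square of the canonical bundle of $Y$,
and hence measures $\abs\omega_v$ on $Y(F_v)$. By the product formula, they
can replace the measures of a gauge form in the definition of Tamagawa
measure.

\begin{lemma}\label{lem:local}
Let $v$ be finite, with uniformizer $\varpi$ and residue field of order $q_v$,
and let $\fq\cO_v=\varpi^n\cO_v$, $n\geq0$. Then
\[
 \int_{Y(F_v)\cap\mathcal K_v}\abs\omega_v\leq C\,q_v^{-nu},
\]
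where $C$ is independent of $v$, $n$ and $\gamma$.
\end{lemma}

\begin{proof}
There is an extension $E\supset F'$ of $F_v$, of bounded degree, such that $Y$
contains a point $\gamma_0\in T(E)$ of the split torus of $\mathcal G$ whose
centralizer is a standard Levi subgroup. Let $P$ be the corresponding standard
parabolic subgroup, $U$ its unipotent radical, and $\bar U$ the opposite one.
The set $\gamma_0U$ is the $P$-conjugacy class of $\gamma_0$, so
$Y_E\cong\mathcal G\times^P\gamma_0U$. Every point of $(\mathcal G/P)(E)$ is
integral, and the Weyl translates of the big cell cover $\mathcal G/P$ over
$\mathbb Z$. Thus every $y\in Y(F_v)\cap\mathcal K_v$ can be written
\[
 y=(w\bar x)\,\gamma_0x\,(w\bar x)^{-1},\qquad
 \bar x\in\bar U(\cO_E),\quad x\in U(E),
\]
for one of $\abs W$ integral Weyl representatives $w$. Then $\gamma_0x$ is
integral and congruent to $1$ modulo $\varpi^n$, and hence so is $x$. Fix $w$.
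Let $z_1,\dots,z_{2u}$ be the root coordinates of $\bar x$, followed by those
of $x$ divided by $\varpi^n$. They lie in $\cO_E$.

The map $x'\mapsto\gamma_0^{-1}x'\gamma_0x'^{-1}$ on $U$ has constant Jacobian
$\det(\Ad\gamma_0^{-1}-1\mid\mathfrak u)$. The square of this number is
$D(\gamma)$ times a unit. Therefore, up to a bounded factor from the Killing
form in a Chevalley basis,
\[
 \abs\omega_v=\abs{\mathrm d\bar x\wedge\mathrm dx}
 =q_v^{-nu}\abs{\mathrm dz_1\wedge\dots\wedge\mathrm dz_{2u}}.
\]
Here the absolute value of $F_v$ is extended to $E$, and the forms are
restricted to the $F_v$-manifold $Y(F_v)$. Expand $z_i$ in an $\cO_v$-basis of
$\cO_E$, with coordinates $z_{ij}\in\cO_v$. The last density is at most the
sum of the boundedly many densities
$\abs{\mathrm dz_{1j_1}\wedge\dots\wedge\mathrm dz_{2u,j_{2u}}}$.

The condition that the matrix entries of $y$ lie in $F_v$ is a system of
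equations of bounded degree in the $z_{ij}$. It defines a variety isomorphic
to an open subset of $Y$. Project this variety to the coordinates
$z_{1j_1},\dots,z_{2u,j_{2u}}$. Points with nonzero Jacobian are isolated in
their fibers, so B\'ezout's theorem bounds their number in each fiber. By
change of variables, each density has integral $O(\vol\cO_v^{2u})=O(1)$.
\end{proof}

At the infinite places we use the following result of Harish-Chandra
\cite{HC66,HC75}. There is a continuous seminorm on the Schwartz space of a
real semisimple group which bounds
\[
 \abs{D(g)}^{1/2}\Bigl|\int_{G/G_g}f(xgx^{-1})\dd x\Bigr|
\]
for all semisimple $g$, the measures being defined by the Killing form. For
regular $g$ this is the continuity of the invariant integral, which holds for
all its derivatives as well. For singular $g$, his limit formula expresses the
left side as a limit of one such derivative. The constant in that formula
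depends only on the conjugacy class of the Lie algebra of $G_g$, so it takes
finitely many values.

Smoothing $\Xi\one_{B_{d+2}}$ on both sides gives a majorant of a fixed
multiple of $\Xi\one_{B_d}$ with Schwartz seminorms $O((1+d)^C)$. Also
$Y(F\otimes\R)$ is a union of boundedly many orbits. Extending functions on
$G$ trivially to the compact factors, we obtain
\begin{equation}\label{eq:arch}
 \int_{Y(F\otimes\R)}\Xi\one_{B_d}\,\abs\omega_\infty\ll(1+d)^C.
\end{equation}

\subsection{The global estimate}

\begin{proposition}\label{prop:class}
Suppose that $d\leq A\log q$, and that all complex conjugates of the
eigenvalues of $\gamma\in\Gamma$ have modulus at most $q^A$. Then
\[
 \int_{\Gamma\backslash G}\sum_{\gamma'\in\Gamma\cap Y}
 (\Xi\one_{B_d})(x^{-1}\gamma'x)\dd x\ll_{A,\epsilon}q^{\dim\bG-u+\epsilon}.
\]
\end{proposition}

\begin{proof}
Put $f=\Xi\one_{B_d}\otimes\one_{\mathcal K}$. By strong approximation, the
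left side is a constant multiple of $\vol(\mathcal K)^{-1}\asymp q^{\dim\bG}$
times
\[
 \mathcal J=\int_{\bG(F)\backslash\bG(\A)}\sum_{\gamma'\in Y(F)}
 f(x^{-1}\gamma'x)\dd x.
\]
Unfold this integral. A $\bG(F)$-orbit in $Y(F)$ with stabilizer $I'$
contributes the Tamagawa number $\tau(I')$ times the integral of $f$ over its
$\bG(\A)$-orbit. The adelic orbits are open in $Y(\A)$, and each contains at
most $\abs{\ker^1(F,I')}$ rational orbits. The groups $I'$ are inner forms of
$I$. By \cite{K84,K88,Chernousov}, both $\tau$ and $\abs{\ker^1}$ are
unchanged by inner twisting, and
\[
 \tau(I)\,\abs{\ker^1(F,I)}=\abs{\pi_0(Z(\widehat I)^{\mathrm{Gal}})}.
\]
This is bounded, since only finitely many root data and Galois actions occur.
Let $\xi$ be the Galois representation on $X^*(I)\otimes\C$. It has no trivial
constituent. The definition of the Tamagawa measure on $Y(\A)$ now gives
\begin{equation}\label{eq:euler}
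 \mathcal J\ll L(1,\xi)\int_{Y(F\otimes\R)}f_\infty\abs\omega_\infty
 \prod_{v<\infty}\Bigl(L_v(1,\xi)^{-1}
 \int_{Y(F_v)\cap\mathcal K_v}\abs\omega_v\Bigr).
\end{equation}

Let $S$ be the set of primes dividing $N_0\fq D(\gamma)$. This ideal has norm
$O(q^C)$, so $C^{\abs S}\ll_\epsilon q^\epsilon$. For $v\notin S$, the group
$I$ has good reduction and $Y(F_v)\cap\mathcal K_v$ is one
$\mathcal K_v$-orbit \cite[Proposition~7.1]{K86}. With $k_v$ the residue
field, its measure is
\[
 \frac{q_v^{-\dim\bG}\,\#\bG(k_v)}{q_v^{-\dim I}\,\#I(k_v)}
 =L_v(1,\xi)\bigl(1+O(q_v^{-2})\bigr).
\]
These places contribute $O(1)$ to \eqref{eq:euler}. By Lemma~\ref{lem:local},
the places in $S$ contribute $O(C^{\abs S}q^{-u})$.

The splitting field of $\xi$ has bounded degree and is unramified outside $S$,
so its discriminant is $O(q^C)$. Since $\xi$ is rational, Artin's induction
theorem expresses a bounded power of $L(1,\xi)$ as a product of bounded powers
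of residues of Dedekind zeta functions of subfields. The Brauer--Siegel
theorem gives $L(1,\xi)\ll_\epsilon q^\epsilon$. Together with
\eqref{eq:arch}, this shows $\mathcal J\ll q^{-u+\epsilon}$.
\end{proof}

\section{Counting conjugacy classes}

Let $r$ be the absolute rank of $\bG$. Let $\omega_1,\dots,\omega_r$ be the
fundamental weights in Bourbaki's numbering, $c_j$ the fundamental characters,
and $\iota$ the opposition involution. The degrees $d_j$ of $W$ satisfy
$\sum d_j=\dim\bG-\nu(\bG)$. Extend each embedding $\sigma:F\to\C$ to
$\overline F$. Suppose we are given dominant $\iota$-invariant real coweights
$H_\sigma$ such that
\begin{equation}\label{eq:t}
 t_j=\frac1{\log q}\sum_\sigma\omega_j(H_\sigma)
 \qquad\text{satisfy}\qquad\sum_jt_j=\dim\bG.
\end{equation}
Call $\gamma\in\Gamma$ \emph{admissible} if, for all $\sigma$ and $j$, the
eigenvalues of $\sigma(\gamma)$ in the $j$th fundamental representation have
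modulus at most $A\ee^{\omega_j(H_\sigma)}$. Here $A$ is a fixed constant.

\begin{proposition}\label{prop:count}
For each $u$, the admissible elements lie in $O(q^u)$ geometric conjugacy
classes of dimension $2u$. The constant is independent of $\fq$ and the
$H_\sigma$.
\end{proposition}

The proof occupies the rest of this section. The case $u=0$ is trivial, since
then $\gamma=1$. We may fix the conjugacy class of the Levi subgroup $I$ over
$\overline F$. The vector $(t_j)$ lies in a simplex. Its vertices come from
the $\iota$-symmetrized fundamental coweights, and are read off from the
inverse Cartan matrix. Linear inequalities for the $t_j$ need only be checked
at these vertices.

\subsection{Sizes and orders}

Let $\mathfrak b$ be a fractional ideal of a fixed number field. The number of
$x$ in a coset of $\mathfrak b$ with $\abs{\sigma x}\leq T_\sigma$ for all
embeddings $\sigma$ is
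\begin{equation}\label{eq:box}
 O\Bigl(1+\prod_\sigma T_\sigma\big/\mathrm N\mathfrak b\Bigr).
\end{equation}
To see this, subdivide the box at one place until the norm of a difference of
two points in a piece is less than $\mathrm N\mathfrak b$.

A regular class function $x$ on $\bG$, defined over $F$, has \emph{size} $t$
if $\abs{\sigma x(\gamma)}\ll T_\sigma$ for the elements $\gamma$ under
consideration, with $\prod T_\sigma=q^t$. If its weights lie in the convex
hull of $W\lambda$, with $\lambda$ dominant, then it has size
$\sum_\sigma\lambda(H_\sigma)/\log q$.

A sequence $x_1,\dots,x_k$ has \emph{orders} $e_1,\dots,e_k$ if, for each $j$,
some difference $x_j-\phi_j(x_1,\dots,x_{j-1})$ vanishes to order at least
$e_j$ at the identity, where $\phi_j$ is a polynomial over $\overline F$. By
Chevalley's restriction theorem this can be checked on a maximal torus. Such a
difference lies in the $e_j$th power of the ideal generated by the entries of
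$\gamma-1$. Hence, once $x_1(\gamma),\dots,x_{j-1}(\gamma)$ are given,
$x_j(\gamma)$ lies in one coset of $N_1^{-1}\fq^{e_j}$, for a fixed integer
$N_1$. The order $e_1=2$ is always available.

\begin{lemma}\label{lem:box}
Let $x_1,\dots,x_k$ have sizes $\tau_j$ and orders $e_j\leq\tau_j$. A
subvariety of affine $k$-space of dimension $l$ and bounded degree contains
\[
 O\Bigl(\max_{\abs J=l}q^{\sum_{j\in J}(\tau_j-e_j)}\Bigr)
\]
of the points $(x_1(\gamma),\dots,x_k(\gamma))$.
\end{lemma}

\begin{proof}
By \eqref{eq:box}, the $j$th coordinate takes $O(q^{\tau_j-e_j})$ values once
the earlier ones are fixed. On an irreducible component, either $x_1$ is
constant, or each of its $O(q^{\tau_1-e_1})$ level sets has smaller dimension
and bounded degree. Induct on $k$.
\end{proof}

For the classical groups we use the lemma with $l=k$, for a map
$(x_1,\dots,x_k)$ which is an immersion at the relevant points of a fixed
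subvariety of the torus. Such points are isolated in their fibers, so each
fiber contains boundedly many. The number of classes is then $O(q^\theta)$
with $\theta=\sum(\tau_j-e_j)$, and we must show $\theta\leq u$.

\subsection{Type \texorpdfstring{$A_{n-1}$}{A}}

The vertices are $t_j=(n^2-1)\min(i,j,n-j)/(i(n-i))$ for $1\leq i\leq n/2$.
Thus $t_l$ is nondecreasing for $l\leq n/2$, and $t_l\geq2l+1$ there. For
these $l$ put
\[
 x_{2l-1}=c_l+c_{n-l},\qquad x_{2l}=\delta(c_l-c_{n-l}),
\]
where the constant $\delta\neq0$ makes $x_{2l}$ rational over $F$. Both have
size $t_l$. Let $p_l=\Tr\gamma^l$. By Newton's identities, $x_{2l-1}$ and
$x_{2l}$ are nonzero multiples of $p_l+p_{-l}$ and $p_l-p_{-l}$, up to
polynomials in $x_1,\dots,x_{2l-2}$. Write the eigenvalues as $\ee^{z_i}$ with
$\sum z_i=0$. Some combination of $1,\cosh z,\dots,\cosh lz$ vanishes to order
$2l$, and some combination of $z,\sinh z,\dots,\sinh lz$ vanishes to order
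$2l+1$. In both, the last function has nonzero coefficient. Therefore
$x_{2l-1}$ and $x_{2l}$ have orders $2l$ and $2l+1$ relative to
$x_1,\dots,x_{2l-2}$.

Suppose that $\gamma$ has distinct eigenvalues $\lambda_0,\dots,\lambda_k$
with multiplicities $n_i$. With $s=n-1-k$, we have $\nu(I)\leq s(s+1)/2$. Work
on the variety $\prod\lambda_i^{n_i}=1$, with tangent coordinates
$v_i=n_i\,\mathrm d\log\lambda_i$. The kernel of the differential of
$(x_1,\dots,x_{2l})$ is given by $\sum_iv_i\lambda_i^j=0$ for $\abs j\leq l$.
By Vandermonde's determinant, the differential has rank $\min(2l,k)$. If $k$
is even, $(x_1,\dots,x_k)$ is therefore an immersion. If $k$ is odd, at each
point either this map or $(x_1,\dots,x_{k-1},x_{k+1})$ is an immersion.

In either case we may use the orders $2,\dots,k+1$. The sizes are the $k$
smallest of $t_1,\dots,t_{n-1}$, whose mean is $n+1$. Hence
\[
 \theta\leq k(n+1)-\frac{k(k+3)}2=\frac{n(n-1)}2-\frac{s(s+1)}2\leq u.
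\]

\subsection{Types \texorpdfstring{$B_n$, $C_n$ and $D_n$}{B, C and D}}

Write the eigenvalues in the standard representation as $\lambda_i^{\pm1}$,
$1\leq i\leq n$, with an extra $1$ in type $B$. Put
$y_i=2-\lambda_i-\lambda_i^{-1}$. No $y_i$ equals $4$, since $-1$ is not an
eigenvalue. The $j$th elementary symmetric function $a_j$ of the $y_i$
vanishes to order $2j$. Until the last paragraph we exclude triality, so $a_j$
is defined over $F$. Put $m=n$ in types $B$ and $C$, and $m=n-1$ in type $D$.
For $j\leq m$, the function $a_j$ has size
\[
 b_j=\frac1{\log q}\sum_\sigma(\varepsilon_1+\dots+\varepsilon_j)(H_\sigma),
\]
in the usual coordinates $\varepsilon_i$. The sequence $0,b_1,\dots,b_m$ is
nondecreasing and concave. Condition \eqref{eq:t} reads
\[
 \sum_{j\leq n}b_j=n(2n+1),\qquad
 \tfrac12b_n+\sum_{j<n}b_j=n(2n+1),\qquad
 \sum_{j<n}b_j=n(2n-1)
\]
in types $C$, $B$ and $D$ respectively. At the vertices $b_j$ is proportional
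to $\min(i,j)$. This gives $b_j\geq2j$ in type $C$, and $b_j\geq\min(4j,2n)$
in types $B$ and $D$. By concavity, $b_m/2$ is at most the mean of
$b_1,\dots,b_{m-1}$. We deduce:
\begin{itemize}
\item[($*$)] Consider the list $b_m/2,b_1,\dots,b_{m-1}$, with its first entry
taken once or twice. Deleting a final segment of $b_1,\dots,b_{m-1}$ does not
increase the mean of the list.
\end{itemize}

Suppose that $n_0$ of the $y_i$ vanish and that the others take $k\geq1$
distinct values. Relabel these as $y_1,\dots,y_k$, with multiplicities $n_i$,
and put $s=n-k$. The root system of $I$ is the product of the $A_{n_i-1}$ and
a system of the type of $\bG$ and of rank $n_0$. Hence $\nu(I)\leq s^2$. In
type $D$ with $n_0\geq1$ we have $\nu(I)\leq s(s-1)$. We use the tangent
coordinates $v_i=n_i\,\mathrm dy_i$. The differentials of $a_1,\dots,a_l$
vanish exactly when $\sum v_iy_i^j=0$ for $0\leq j<l$.

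\medskip\noindent\emph{Type $C$.}
The map $(a_1,\dots,a_k)$ is an immersion with orders $2,4,\dots,2k$. Thus
\[
 \theta\leq k(2n+1)-k(k+1)=n^2-s^2\leq u.
\]

\noindent\emph{Type $B$.}
The spin character $z$ has size $b_n/2$, and
\begin{equation}\label{eq:spin}
 z^2=\prod_{i=1}^n(2+\lambda_i+\lambda_i^{-1})=\sum_{j=0}^n(-1)^j4^{n-j}a_j.
\end{equation}
So $a_j$ agrees with a polynomial in $z,a_1,\dots,a_{j-1}$ to order $2j+2$.
The sequence $z,a_1,\dots,a_{k-1}$ therefore has orders $2,4,\dots,2k$, and
these do not exceed the sizes. The equation $\mathrm dz=0$ reads
$\sum v_i/(4-y_i)=0$, so the map is an immersion by Vandermonde's determinant.
By ($*$), again $\theta\leq k(2n+1)-k(k+1)\leq u$.

\medskip\noindent\emph{Type $D$, $n\geq4$.}
Let $z_\pm$ be the half-spin characters and $t_\pm$ the corresponding $t_j$.
Then $t_++t_-=b_{n-1}$, and the vertices give $t_\pm\geq n$. The sum
$z=z_++z_-$ satisfies \eqref{eq:spin}. The difference satisfies
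$(z_+-z_-)^2=\pm a_n$, so it vanishes to order $n$.

If $n_0\geq1$, then $z=2z_+=2z_-$ at $\gamma$, so $z$ has size $b_{n-1}/2$.
Use $z,a_1,\dots,a_{k-1}$ as in type $B$. The list in ($*$), with its first
entry taken once, has sum $n(2n-1)-b_{n-1}/2\leq2n(n-1)$, and hence mean at
most $2n$. Thus
\[
 \theta\leq2nk-k(k+1)=n(n-1)-s(s-1)\leq u.
\]

If $n_0=0$ and $k\geq2$, use $(z_+,z_-,a_1,\dots,a_{k-2})$. The kernel of its
differential also satisfies $\sum v_i/y_i=0$, so it is an immersion. The pair
$(z_+,z_-)$ takes values in a fixed quadratic \'etale $F$-algebra. Up to fixed
denominators, $z$ is determined modulo $\fq^2$ and $z_\pm\equiv z/2$ modulo
$\fq^n$. So the pair lies in $O(q^{n-2})$ cosets modulo $\fq^n$. By
\eqref{eq:box} it takes $O(q^{b_{n-1}-n-2})$ values. The subsequent $a_j$ have
orders $2j+2$. Applying ($*$) with the first entry taken twice, we get
\[
 \theta\leq k(2n-1)-n-k(k-1)=n(n-1)-s^2\leq u.
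\]

If $n_0=0$ and $k=1$, then $a_1^{n-1}=n^{n-2}a_{n-1}$ at $\gamma$. By ($*$) we
have $b_{n-1}\leq2(2n-1)$, so $a_1$ has size $14/3$ or less. It determines the
class up to bounded ambiguity. There are thus $O(q^3)$ classes, whereas
$u=n(n-1)/2\geq6$.

\medskip\noindent\emph{Triality forms of $D_4$.}
Here $c_1,c_3,c_4$ are conjugate over a cubic field, and
$28/3\leq t_2\leq56/5$. Their differences vanish to order $4$. As above, $c_1$
lies in $O(q^2)$ cosets modulo $\fq^4$. Since $t_1+t_3+t_4=28-t_2\geq12$, the
triple $(c_1,c_3,c_4)$ takes $O(q^{18-t_2})$ values. By \eqref{eq:spin}, $c_2$
has order $6$ relative to the triple. So there are $O(q^{12})$ classes in all,
which settles the regular case. For a singular class, the immersions found
above show that the triple determines the class up to bounded ambiguity. There
are therefore $O(q^9)$ singular classes. The Galois group permutes the three
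classes of Levi subgroups of type $A_3$ transitively, so these do not occur.
Every other proper Levi subgroup has $\nu(I)\leq3$, that is, $u\geq9$.

\subsection{The exceptional types}

We use the orbit sums $m_j=\sum_{\lambda\in W\omega_j}\ee^\lambda$ as
coordinates on the space of semisimple classes. In type $E_6$ we replace
$m_1,m_6,m_3,m_5$ by $F$-rational multiples of $m_1\pm m_6$ and $m_3\pm m_5$,
labelled $1^\pm$ and $3^\pm$. The coordinate labelled $j$ has size $t_j$.

Let $f_1,\dots,f_r$ be basic invariants on the Cartan subalgebra, of degrees
$d_1<\dots<d_r$. They too are local coordinates at the identity class, so the
matrix $(\partial m_j/\partial f_k)(0)$ is invertible. Suppose our coordinates
are ordered as $x_1,\dots,x_r$ so that all leading principal minors are
nonzero. Then $x_1,\dots,x_{j-1},f_j,\dots,f_r$ are formal coordinates. Hence
$x_j$ is a power series in the earlier $x_i$ modulo $(f_j,\dots,f_r)$.
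Truncating it shows that $x_1,\dots,x_r$ have orders $d_1,\dots,d_r$.

\begin{lemma}\label{lem:minors}
There is such an ordering which begins with the labels $1$ for $G_2$; $4,1$
for $F_4$; $1^+,1^-,2$ for $E_6$; $7,1,2,6$ for $E_7$; and $8,1,7,2$ for
$E_8$.
\end{lemma}

\begin{proof}
By Gaussian elimination it suffices to check the leading minors formed from
the listed coordinates. Put $N=\norm x^2$ and $\eta_2=N$. In each even degree
$d>2$ concerned, every product of invariants of lower degree is divisible by
$N$. So a nonzero harmonic invariant $\eta_d$ of degree $d$ can be taken as
the basic one. Applying $\eta_d(\partial)$ to the Taylor series of $m_j$ shows
that the coefficient of $\eta_d$ is $\abs{W\omega_j}\,\eta_d(\omega_j)$, up to
a nonzero factor independent of $j$. This also holds for $d=2$, and settles
$G_2$.

Let $P_d(x)=\sum\langle\beta,x\rangle^d$, summed over the positive long roots,
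normalized by $\norm\beta^2=2$. Then $\Delta P_d=2d(d-1)P_{d-2}$, and the
harmonic projections of the $P_d$ are
\begin{align*}
 F_4:\quad&\eta_6=P_6-\tfrac{15}2N^3;\qquad\qquad
 E_6:\quad\eta_6=P_6-9N^3;\\
 E_7:\quad&\eta_6=P_6-\tfrac{120}{11}N^3,\qquad
  \eta_8=P_8-\tfrac{56}{19}N\eta_6-\tfrac{1680}{143}N^4,\\
 &\eta_{10}=P_{10}-\tfrac{90}{23}N\eta_8-\tfrac{120}{19}N^2\eta_6
   -\tfrac{2016}{143}N^5;\\
 E_8:\quad&\eta_8=P_8-15N^4,\qquad
  \eta_{12}=P_{12}-\tfrac{495}{52}N^2\eta_8-\tfrac{165}8N^6,\\
 &\eta_{14}=P_{14}-\tfrac{91}{16}N\eta_{12}-\tfrac{165}8N^3\eta_8
   -\tfrac{429}{16}N^7.
\end{align*}
We have $P_d(\omega_j)=\sum_ii^dn_i$, where $n_i$ counts the long roots with
$\langle\beta,\omega_j\rangle=i>0$. The data $(N;n_1,n_2,\dots)$ are
\[
\begin{array}{c|llll}
 F_4&\omega_4:(1;6)&\omega_1:(2;8,1)\\
 E_6&\omega_1:(\frac43;16)&\omega_2:(2;20,1)\\
 E_7&\omega_7:(\frac32;27)&\omega_1:(2;32,1)&\omega_2:(\frac72;35,7)
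    &\omega_6:(4;32,10)\\
 E_8&\omega_8:(2;56,1)&\omega_1:(4;64,14)&\omega_7:(6;54,27,2)
    &\omega_2:(8;56,28,8).
\end{array}
\]
After rescaling each row, the matrices $(\eta_d(\omega_j))_{d,j}$ for $F_4$,
$E_6$, $E_7$, $E_8$ are
\[
 \begin{pmatrix}1&2\\-1&8\end{pmatrix},\quad
 \begin{pmatrix}2&3\\-4&9\end{pmatrix},\quad
 \begin{pmatrix}3&4&7&8\\-9&8&14&-24\\9&40&-77&-88\\-9&8&-196&296\end{pmatrix},
 \quad
 \begin{pmatrix}1&2&3&4\\3&-8&27&-72\\7&168&-837&952\\3&-176&-459&5472
 \end{pmatrix}.
\]
Their successive pivots are $(1,10)$, $(2,15)$, $(3,20,-147,480)$ and
$(1,-14,-660,6552)$, so the leading minors are nonzero.

In type $E_6$ we must also consider degree $5$. The functions $m_1+m_6$ and
$m_2$ are even, and $m_1-m_6$ is odd. Its term of degree $5$ is nonzero,
because
\[
 \sum_{\lambda\in W\omega_1}\langle\lambda,\omega_1\rangle^5
 =(\tfrac43)^5+16(\tfrac13)^5-10(\tfrac23)^5\neq0.\qedhere
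\]
\end{proof}

The next table gives lower bounds for the sizes, read from the vertices. The
coordinates before a semicolon are those of Lemma~\ref{lem:minors}. Those
after it may be matched with the remaining degrees in any order.
\[
\begin{array}{c|l|l|l}
 &\text{labels}&\text{sizes at least}&\text{degrees}\\\hline
 G_2&1;\ 2&4;\ 8&2;\ 6\\
 F_4&4,1;\ 3,2&6,9;\ 13,18&2,6;\ 8,12\\
 E_6&1^+,1^-,2;\ 3^+,3^-,4&7,7,9;\ 14,14,19&2,5,6;\ 8,9,12\\
 E_7&7,1,2,6;\ 3,5,4&7,9,14,15;\ 19,23,29&2,6,8,10;\ 12,14,18\\
 E_8&8,1,7,2;\ 6,3,5,4&10,17,21,25;\ 32,34,42,51&2,8,12,14;\ 18,20,24,30
\end{array}
\]
For every matching, each excess (size minus order) is positive. The excesses
sum to $\dim\bG-\sum d_j=\nu(\bG)$. Let $s$ be the semisimple rank of $I$. The
classes to be counted lie on the image of the connected center of $I$, a fixed
variety of dimension $r-s$. By Lemma~\ref{lem:box}, it suffices to show that
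any $s$ excesses sum to at least $\nu(I)$. This is trivial for $s=0$. For
$s=1,\dots,r-2$ the table gives
\[
\begin{array}{c|l|l}
 &\text{sum of $s$ excesses at least}&\text{largest }\nu(I)\\\hline
 F_4&1,4&1,4\\
 E_6&2,4,7,12&1,3,6,12\\
 E_7&1,4,9,14,20&1,3,6,12,20\\
 E_8&2,10,19,28,38,49&1,3,6,12,20,36.
\end{array}
\]

It remains to treat $s=r-1$. Let $\mathsf h$ be the Coxeter number. The mean
of the $t_j$ is $\mathsf h+1$, so $t_j\leq\mathsf h+1$ for some $j$. The
function $m_j+m_{\iota j}$ has positive coefficients, so it is nonconstant on
every one-dimensional subtorus. It has order $2$, and hence there are
$O(q^{\mathsf h-1})$ classes. The simple root outside $I$ is joined to the
highest root by a chain of $\mathsf h-1$ positive roots, none of which belongs
to $I$. Thus $u\geq\mathsf h-1$. This completes the proof of
Proposition~\ref{prop:count}.\qed

\section{Proofs of the density theorems}

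\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=1+\alpha\log V_N$ in Proposition~\ref{prop:master}. By
Lemma~\ref{lem:wirp}, $R^C\cS_{\Gamma_N}(R)\ll V_N^{1+\epsilon}$. Each $\pi$
with $p(\pi)\geq p$ has weight at least $V_N^{\alpha(1-2/p)}$. The choice
$Q_0=Q=(1+L)^{1/2}$ gives \eqref{eq:main}, since
\[
 a+\dim(G/K)=\tfrac12(\dim G+\rk G).
\]
For spherical unitary $\pi$, the real part of $\chi_\pi$ is bounded. Taking
$Q_0$ constant and $Q=Q_0(1+L)^{1/2}$ gives \eqref{eq:main-sph}.
\end{proof}

\begin{remark}\label{rem:sharp}
For fixed $\Gamma$, Weyl's law on $\Gamma\backslash G/K$ shows that the power
of $L$ in \eqref{eq:main-sph} is attained at $p=2$. For \eqref{eq:main}, use
the Laplacian on $\Gamma\backslash G$ defined by the Cartan inner product. It
has $\asymp Q^{\dim G}$ eigenvalues below $Q^2$. Their eigenfunctions lie in
representations with $\norm{\chi_\pi}\ll Q$. By Lemma~\ref{lem:K-types}, each
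such representation contains $O(Q^{(\dim G-\rk G)/2})$ of them. Hence
$M(CQ^2,\Gamma,2)\gg Q^{(\dim G+\rk G)/2}$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:equivalence}]
Theorem~\ref{thm:main} shows that (1) implies (2). The infinitesimal character
is continuous in the Fell topology, so (2) implies (3). Spherical
representations of bounded height form a precompact set, so (3) implies (4).

Assume (4). Fix a large $s$, and a smooth $K$-bi-invariant $f$ with
$\one_{B_{s+2}}\leq f\leq\one_{B_{s+3}}$. Given $0\leq d\leq2\alpha\log V_N$,
choose $n\geq2$ with $d\leq ns\leq d+2s$. Then $\one_{B_d}\leq C^nf^{*n}$,
with $C$ independent of $s$. The trace formula gives
\[
 \cT_{\Gamma_N}(\one_{B_d})\leq C^n\sum_{\pi\ \mathrm{spherical}}
 m(\pi,\Gamma_N)\abs{\hat f(\pi)}^n,
\]
where $\hat f$ is the spherical transform. Since $f$ is smooth,
$\abs{\hat f(\pi)}\leq\Lambda(\pi)^{-\dim G}$ once $\Lambda(\pi)>L(s)$. These
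terms of the sum total $O(V_N)$, by Proposition~\ref{prop:master} with $R=1$
and \eqref{eq:trivial}. For the other terms we use
$\abs{\hat f(\pi)}\leq s^C\ee^{s(1+\vartheta(\pi))/2}$. Dividing the range of
$\vartheta$ into intervals of length $\epsilon$ and applying (4), we find
\[
 \sum_{\Lambda(\pi)\leq L(s)}m(\pi,\Gamma_N)\,\ee^{d\vartheta(\pi)/2}
 \ll_{s,\epsilon}V_N^{1+2\epsilon},
\]
the sum being over spherical $\pi$. Therefore
$\cT_{\Gamma_N}(\one_{B_d})\ll_{s,\epsilon}(Cs^C)^n\ee^{d/2}V_N^{1+2\epsilon}$.
For $s$ large in terms of $\epsilon$, we have
$(Cs^C)^n\ll_\epsilon V_N^\epsilon$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congruence}]
We claim that
\begin{equation}\label{eq:goal}
 \cS_{\Gamma(\fq)}(1+\log V(\fq))\ll_\epsilon V(\fq)^{1+\epsilon}.
\end{equation}
By \eqref{eq:trivial} we may assume that $q$ is large. Let
$\Gamma=\Gamma(N_0\fq)$ be as in Section~\ref{sec:class}, and put
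$R=\dim\bG\cdot\log q$. By monotonicity and Lemma~\ref{lem:sieve}(2), it
suffices to prove $\cS_\Gamma(R)\ll q^{\dim\bG+\epsilon}$.

Cover $B_R$ by $O(R^C)$ sets $\cE=\{g:\norm{\mu(g)-H^0}\leq1\}$, with
$H^0\in\overline{\mathfrak a^+}$ and $2\rho(H^0)\leq R$. By Cauchy--Schwarz
and Lemma~\ref{lem:sieve}(1), it is enough to show for each of them that
\begin{equation}\label{eq:goal2}
 \cT_\Gamma(\Xi\one_{\cE\cE^{-1}})\ll_\epsilon q^{\dim\bG+\epsilon}.
\end{equation}
For an embedding $\sigma$ of $F$, let $H^0_\sigma$ be the dominant coweight of
the complex group determined by the corresponding component of $H^0$. It is
zero at the compact places. Put $H_\sigma=H^0_\sigma+\iota H^0_\sigma$. Then
\[
 \sum_\sigma\sum_j\omega_j(H_\sigma)=2\rho(H^0)\leq\dim\bG\cdot\log q.
\]
The $\sigma$-component of an element of $\cE\cE^{-1}$ has operator norm
$O(\ee^{\omega_j(H_\sigma)})$ in the $j$th fundamental representation. Add a
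multiple of the sum of the positive coroots to one $H_\sigma$ so that
\eqref{eq:t} holds. Every $\gamma$ which contributes to \eqref{eq:goal2} is
then admissible. By Proposition~\ref{prop:count}, these elements lie in
$O(q^u)$ geometric classes of dimension $2u$. Since
$\cE\cE^{-1}\subset B_{2R+C}$, Proposition~\ref{prop:class} bounds the
contribution of each class by $O(q^{\dim\bG-u+\epsilon})$. Summing over $u$
proves \eqref{eq:goal2}, and hence \eqref{eq:goal}.

Lemma~\ref{lem:wirp} now gives the weak injective radius property with
$\alpha=1$, and Theorem~\ref{thm:main} gives \eqref{eq:SX}. Finally,
$\Gamma(\fq)$ is normal in the cocompact lattice $\Gamma(1)$, so
\[
 \#(\Gamma(\fq)\cap B_d)\ll V(\fq)^{-1}\cT_{\Gamma(\fq)}(\one_{B_{d+C}}).
\]
Parts (2) and (3) of Lemma~\ref{lem:sieve}, together with \eqref{eq:goal},
bound the right side by
\[
 (1+d)^CV(\fq)^\epsilon\,\ee^{d/2}\bigl(1+\ee^{d/2}/V(\fq)\bigr).
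\]
This is \eqref{eq:SX-count}.
\end{proof}

\end{document}
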